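\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Af}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Dbar}{\overline{D}}
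\newcommand{\kbar}{\overline{k}}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}

\title[Ihara's Lemma on N\'eron models]{Ihara's Lemma for Shimura curves over
totally real fields on N\'eron models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Ihara's lemma for a Shimura curve holds on the N\'eron model of its
Jacobian, over the integers of any finite extension of the base field. At a
non-Eisenstein maximal ideal of residue characteristic $l$, the degeneracy map is a
monomorphism of group schemes, and the sequences defining the new quotient and the new
subvariety are exact on Lie algebras. If the level is neat away from $l$, no further
condition is needed on $l$, on the Galois image, or on the reduction of the curve. For
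odd $l$ we remove the neatness condition outside one dihedral case, in which we give a
counterexample.
\end{abstract}
\maketitle

\section{Introduction}

Let $N\geq1$ and let $p\nmid N$ be a prime. The two degeneracy maps from $X_0(Np)$ to
$X_0(N)$ induce a homomorphism of Jacobians
\[\pi^*:J_0(N)^2\to J_0(Np).\]
Ribet \cite{Ri84} computed its kernel using a theorem of Ihara \cite{Ih}. The part of
the answer that matters for level raising is the following.

\begin{theorem*}[Ihara's Lemma]
No non-Eisenstein maximal ideal of the Hecke algebra lies in the support of
$\ker\pi^*$.
\end{theorem*}

This is a statement in characteristic zero. It controls the lattices in \'etale
cohomology. It does not directly control the reduction of $\pi^*$ modulo a prime, or
the lattices of differential forms.

Now let $F$ be a totally real field and let $X_K$ be a compact Shimura curve over $F$,
attached to a quaternion algebra $D$ and a sufficiently small level $K$. Let $\pf$ be a
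finite place where $D$ and $K$ are unramified. Put $J_K=\Pic^0(X_K)$. The degeneracy
maps give
\[\pi^*:J_K^2\to J_{K_0(\pf)},\qquad \pi_*:J_{K_0(\pf)}\to J_K^2.\]
Let $J^{\new}$ be the cokernel of $\pi^*$ and $J_{\new}$ the identity component of
$\ker\pi_*$. Let $R$ be the ring of integers in an arbitrary finite extension of $F$,
or of a non-archimedean completion of $F$. Calligraphic letters denote N\'eron models
over $R$. Our main result is:

\begin{theorem}\label{thm:main}
Let $\mf$ be a non-Eisenstein maximal ideal of the Hecke algebra, of residue
characteristic $l$. Assume one of the following:
\begin{itemize}
\item[(a)] $K$ is neat away from $l$;
\item[(b)] $l>2$, and if $[F(\zeta_l):F]=2$ then $\rhobar_\mf$ is not induced from
$F(\zeta_l)$.
\end{itemize}
Then:
\begin{enumerate}
\item For every $R$-algebra $\Lambda$, the map
$\pi^*:\Jc_K(\Lambda)_\mf^2\to\Jc_{K_0(\pf)}(\Lambda)_\mf$ is injective.
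\item The following sequences are exact after localization at $\mf$:
\begin{gather*}
0\to(\Lie\Jc_K)^2\xrightarrow{\pi^*}\Lie\Jc_{K_0(\pf)}\to\Lie\Jc^{\new}\to0,\\
0\to\Lie\Jc_{\new}\to\Lie\Jc_{K_0(\pf)}\xrightarrow{\pi_*}(\Lie\Jc_K)^2\to0.
\end{gather*}
\end{enumerate}
\end{theorem}

Neatness away from $l$, defined in section~\ref{ss:curves}, is the usual rigidity
condition for integral models. Under (a) we allow $l=2$, $\pf\mid l$, any level and any
ramification of $D$ above $l$, and any absolutely irreducible $\rhobar_\mf$.

When $\Lambda$ is an algebraically closed field of characteristic zero, part (1) is
equivalent to the injectivity of
\begin{equation}\label{eq:etale}
H^1(X_K,\FF_l)_\mf^2\to H^1(X_{K_0(\pf)},\FF_l)_\mf,
\end{equation}
which is Ihara's Lemma in its usual form. Diamond and Taylor \cite{DT} proved this over
$\QQ$ under conditions on $l$ that include good reduction. Skinner and Zhang \cite{SZ}
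gave a version for a multiplicative case. Manning and Shotton \cite{MS} proved it for
all $F$ when $l>2$ and the image of $\rhobar_\mf$ contains a conjugate of
$SL_2(\FF_l)$, with a further condition if $l=5$. Their hypothesis implies (b), so
Theorem~\ref{thm:main} contains their theorem. (Non-constant coefficients reduce to
constant ones by \cite[\S6.1]{MS}.)

Our main concern is with the fibres of characteristic $l$. By a theorem of Raynaud, an
embedding of semistable abelian varieties extends to an embedding of N\'eron models if
the absolute ramification index is less than $l-1$ \cite[\S7.5]{BLR}. Outside this range
there is no such principle. For instance, let $E$ be an elliptic curve with
supersingular reduction and let $C_1\ne C_2$ be subgroups of order $l$. Then
$E\to E/C_1\times E/C_2$ is an embedding whose reduction has kernel $\alpha_l$. The
distinction persists for Shimura curves: in section~\ref{ss:example} we give an example,
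satisfying neither (a) nor (b), in which \eqref{eq:etale} is injective and
Theorem~\ref{thm:main}(1) is false. We do not treat Eisenstein ideals, or $l=2$ without
neatness.

An element of the kernel of $\pi^*$, in any cohomology theory, gives a class fixed by
$SL_2(F_\pf)$. We first show that such classes are Eisenstein in $H^0$ of \emph{every}
Hecke-equivariant coherent sheaf in characteristic $l$. For modular forms on a smooth
special fibre this goes back to \cite{DT}. As in Serre's letter \cite{Se}, the method is
to restrict to supersingular points, where a definite quaternion algebra acts.

Next we need \eqref{eq:etale} for all non-Eisenstein $\mf$, and we include a proof. As
in \cite{Ri90} and \cite{MS}, we use the reduction of $X_{K_0(\qf)}$ at an auxiliary
prime $\qf$. We let $\qf$ range over a set of positive density and then study periods
along closed geodesics. The use of class field theory for tori to exploit such a set of
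primes is taken from work of Prasad and Rapinchuk on the congruence kernel
\cite{PR,Ra}. The Hecke relation that we use is the analogue of the norm relation for
Heegner points.

Frobenius combines these two results into Ihara's Lemma for $H^1(\Oc)$ of a reduced
special fibre. The structure sheaf of the special fibre of any normal model embeds in an
iterated extension of reduced ones. We know nothing about the cokernel of this
embedding, which is why the first step must cover all equivariant sheaves. Finally, Tate
duality turns the results on $H^0(\omega)$ and $H^1(\Oc)$ into part (2) of the theorem,
and part (1) follows.

\subsection{Applications}

\subsubsection{De Rham cohomology}
Mazur and Messing \cite[I.5]{MM} construct a canonical vector extension of the identity
component of a N\'eron model $\Ac$. Its Lie algebra $\DD(A)$ lies in a functorial exact
sequence
\[0\to(\Lie\Ac^\vee)^*\to\DD(A)\to\Lie\Ac\to0,\]
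where $\Ac^\vee$ is the N\'eron model of the dual of $A$. The module $\DD(J_K)$ is a
lattice in the de Rham cohomology of $X_K$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, the sequence
\[0\to\DD(J_K)^2_\mf\to\DD(J_{K_0(\pf)})_\mf\to\DD(J^{\new})_\mf\to0\]
is exact.
\end{corollary}
\begin{proof}
This complex is an extension of the first sequence of Theorem~\ref{thm:main}(2) by the
dual of the second. Duality replaces $\rhobar_\mf$ by a twist, which preserves the
hypotheses.
\end{proof}

\subsubsection{Manin constants}
The first sequence of Theorem~\ref{thm:main}(2) shows that, at $\mf$, the N\'eron
differentials of $J^{\new}$ are saturated among those of $J_{K_0(\pf)}$. This is the
non-Eisenstein part of the analogue of Manin's conjecture for the $\pf$-new quotient. It
includes the places of additive reduction.

\subsubsection{Higher weight}
At places of good reduction we obtain Ihara's Lemma for coherent cohomology in both
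degrees and every even weight.

\begin{theorem}\label{thm:weight}
Let $K$ be neat away from $l$ and unramified at a place $\lf\mid l$ with $\lf\ne\pf$.
Write $Z_K$ for the geometric special fibre of $X_K$ at $\lf$, and $\Omega$ for its
cotangent sheaf. For non-Eisenstein $\mf$, $i\in\{0,1\}$ and $j\in\ZZ$, the map
\[\pi^*:H^i(Z_K,\Omega^j)^2_\mf\to H^i(Z_{K_0(\pf)},\Omega^j)_\mf\]
is injective.
\end{theorem}

By Serre duality, the trace map $\pi_*$ is then surjective at $\mf$ on mod $l$ modular
forms of every even weight.

\subsection{Outline of the paper}
Section~\ref{s:shimura} collects what we need about Shimura curves.
Sections~\ref{s:sections}, \ref{s:generic} and~\ref{s:special} treat coherent $H^0$,
\'etale $H^1$ and coherent $H^1$ in turn. Section~\ref{s:neron} contains lemmas on
N\'eron models. In section~\ref{s:ihara} we prove Theorem~\ref{thm:main} and give the
counterexample.

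\subsection{Notation}
We write $\Af$ for the finite adeles of $F$, with superscripts indicating omitted
places, and $\varpi_w$ for a uniformizer at $w$. We put $\FF=\overline{\FF}_l$. \'Etale
cohomology of a curve is always geometric. Hecke modules that are finitely generated
over $\ZZ_l$ are localized over the Hecke algebra with $\ZZ_l$-coefficients, so that
their localizations are direct summands. This convention does not affect
Theorem~\ref{thm:main}(2), where the complexes have finite homology.

\section{Shimura curves}\label{s:shimura}

\subsection{}\label{ss:curves}
Let $D$ be a quaternion division algebra over $F$ that splits at exactly one infinite
place $\tau$. Put $G=D^\times$ and let $G^1$ be the norm one subgroup. Let $G(F)^+$
consist of the elements whose norm is positive at $\tau$. For a compact open subgroup
$K\subset G(\Af)$, the curve $X_K/F$ has complex points
\[G(F)^+\backslash\big(G(\Af)/K\times\mathcal H\big),\]
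where $\mathcal H$ is the upper half plane. All levels are assumed \emph{sufficiently
small}: in each group $G(F)^+\cap gKg^{-1}$, only scalars have fixed points in
$\mathcal H$.

If $g^{-1}K'g\subset K$, right translation by $g$ defines $\rho_g:X_{K'}\to X_K$. We
call $K$ \emph{unramified} at $w$ if $D$ splits at $w$ and $K=K^wGL_2(\Oc_{F,w})$. In
that case $K_0(w)$ denotes the subgroup of elements that are upper triangular modulo
$w$. The degeneracy maps $\pi_1,\pi_2:X_{K_0(w)}\to X_K$ are the $\rho_g$ for $g=1$ and
$g=\diag(\varpi_w^{-1},1)$. We write $\pi^*=\pi_1^*+\pi_2^*$ and
$\pi_*=(\pi_{1*},\pi_{2*})$.

We call $K$ \emph{neat at $w_0$} if no element of its image in $G(F_{w_0})$ has
eigenvalues whose ratio is a root of unity other than $1$. It is \emph{neat away from
$l$} if it is neat at some $w_0\nmid l$.

\subsection{}\label{ss:hecke}
Fix $l$, $\pf$, and a level $K$ unramified at $\pf$. Let $S$ be a finite set of finite
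places containing $\pf$, the places above $l$, and the places where $K$ is not
unramified. Let $\TT=\ZZ[T_v,S_v^{\pm1}:v\notin S]$, where $T_v$ and $S_v$ are the
double coset operators of $\diag(\varpi_v,1)$ and $\diag(\varpi_v,\varpi_v)$. This ring
acts on cohomology and on Picard schemes by pullback and trace.

A maximal ideal $\mf\ni l$ is \emph{non-Eisenstein} if there is an absolutely
irreducible continuous $\rhobar_\mf:\Gal(\overline F/F)\to GL_2(\TT/\mf)$ for which
$\Frob_v$ has characteristic polynomial $X^2-T_vX+\Nm(v)S_v$ for all $v\notin S$. From
now on $\mf$ is such an ideal. When we enlarge $S$, we replace $\mf$ by its intersection
with the smaller Hecke algebra.

The adjoint involution of $\TT$ is given by $T_v^*=S_v^{-1}T_v$ and $S_v^*=S_v^{-1}$. It
takes $\mf$ to a non-Eisenstein ideal $\mf^*$, whose Galois representation is a twist of
$\rhobar_\mf$.

Put
\[\eta_v=T_v^2-(1+\Nm(v))^2S_v.\]
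In a smooth representation of $GL_2(F_v)$, this operator kills every vector fixed by
both $GL_2(\Oc_{F,v})$ and $SL_2(F_v)$. By strong approximation $G^1(\Af)$ acts
trivially on geometric connected components. So $\eta_v$ kills all functions on the set
of geometric components of $X_K$.

\begin{lemma}\label{lem:v}
There are infinitely many $v$ with $\Nm(v)\equiv1\pmod l$ and $\eta_v\notin\mf$.
\end{lemma}
\begin{proof}
If $\Nm(v)\equiv1$, then $\eta_v\bmod\mf$ is the discriminant of
$\rhobar_\mf(\Frob_v)$. If the lemma failed, Chebotarev's theorem would show that the
projective image of $\Gal(\overline F/F(\zeta_l))$ is an $l$-group. If this group is
nontrivial it has a unique fixed point in $\mathbb P^1(\FF)$, which by normality is
fixed by $\Gal(\overline F/F)$. If it is trivial, the projective image of $\rhobar_\mf$
is cyclic. Both cases contradict absolute irreducibility.
\end{proof}

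\begin{lemma}\label{lem:pullback}
For levels $K''\subset K'$, the kernel of $H^1(X_{K'},\FF)\to H^1(X_{K''},\FF)$ is
killed by $\eta_v$ for almost all $v$.
\end{lemma}
\begin{proof}
We may assume that $K''$ is normal in $K'$. By Hochschild--Serre the kernel is then
$H^1(\Gal(X_{K''}/X_{K'}),H^0(X_{K''},\FF))$.
\end{proof}

\subsection{}\label{ss:towers}
Put $H=GL_2(F_\pf)\times GL_2(\Af^S)$ and write $K=K^H\times K_H$, with $K_H$ the
standard maximal compact subgroup of $H$. The letter $U$ denotes an open subgroup of
$K_H$ containing the centre of $K_H$.

A \emph{tower} is an inverse system of schemes $(Z_U)$, in which $Z_{U'}\to Z_U$ is a
$U/U'$-torsor whenever $U'$ is normal in $U$, together with an action of $H$ on
$Z=\varprojlim Z_U$ extending that of $K_H$. The curves $X_{K^HU}$ form a tower $X$,
because the condition on the centre makes $F^\times\cap K^HU$ independent of $U$. An
equivariant morphism of towers forms cartesian squares with the transition maps.

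An \emph{equivariant coherent sheaf} is a coherent sheaf on $Z_{K_H}$ with an action of
$H$ on its pullback to $Z$, extending the natural action of $K_H$. These sheaves form an
abelian category. Since the transition maps are \'etale, they are preserved by direct
image under proper equivariant morphisms. For curves over $\FF$ they are also preserved
by direct image under the absolute Frobenius.

Consider a tower of proper schemes over an algebraically closed field. Let $\Fc$ be a
constant \'etale sheaf, or an equivariant coherent sheaf in characteristic $l$. Put
\[\HH^i(Z,\Fc)=\HH^i(\Fc)=\varinjlim H^i(Z_U,\Fc)_\mf,\]
where $U$ shrinks only at $\pf$. This is a smooth representation of $GL_2(F_\pf)$. We
call a vector \emph{invariant} if it is fixed by $SL_2(F_\pf)$.

\begin{lemma}\label{lem:formal}
Suppose that $i=0$, or that $i=1$ and $\HH^0(\Fc)=0$. Then the transition maps defining
$\HH^i(\Fc)$ are injective. If moreover $\HH^i(\Fc)$ has no nonzero invariant vector,
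then $\pi^*$ is injective on $H^i(Z_{K_H},\Fc)_\mf^2$.
\end{lemma}
\begin{proof}
The first assertion is clear for $i=0$ and follows from Hochschild--Serre for $i=1$. If
$\pi_1^*f_1+\pi_2^*f_2=0$, then $f_1$ is fixed by $GL_2(\Oc_{F,\pf})$ and by its
conjugate under $\diag(\varpi_\pf^{-1},1)$. These generate a group containing
$SL_2(F_\pf)$. Hence $f_1=0$, and then $f_2=0$.
\end{proof}

\subsection{}
We recall the integral models at maximal level. The split case is due to Morita, Carayol
and Jarvis \cite{Ca,Ja}; see also \cite[\S2]{MS}. The ramified case is the
\v Cerednik--Drinfeld uniformization \cite{BZ,Va}.

\begin{theorem}\label{thm:models}
Let $w$ be a finite place, and let $K'=K'^wK'_w$ be maximal at $w$ and neat at another
place. Let $\Dbar$ be the totally definite quaternion algebra obtained from $D$ by
changing the invariants at $w$ and $\tau$. Put $\Gbar=\Dbar^\times$, and identify
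$\Gbar(\Af^w)$ with $G(\Af^w)$.
\begin{enumerate}
\item The curve $X_{K'}$ has a proper model over $\Oc_{F,w}$, which is smooth if $D$
splits at $w$ and semistable otherwise. As $K'^w$ varies, the transition maps are finite
\'etale and the action of $G(\Af^w)$ extends to the models.
\item Let $Z_{K'}$ be the geometric special fibre. Call a closed point \emph{basic} if it
is supersingular or if $D$ ramifies at $w$. Every connected component contains a basic
point. The set of basic points is, $G(\Af^w)$-equivariantly,
\[\Gbar(F)\backslash\big(\mathcal M\times G(\Af^w)/K'^w\big),\]
where $\mathcal M$ is a $\Gbar(F_w)$-set with open stabilizers. In the split case
$\mathcal M=\Gbar(F_w)/\Oc_{\Dbar,w}^\times$.
\item In the split case $X_{K'_0(w)}$ has a semistable model, on which $\pi_1$ and
$\pi_2$ are finite flat. Its geometric special fibre consists of two copies
$i_1(Z_{K'})$ and $i_2(Z_{K'})$, crossing at the supersingular points. The maps
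$\pi_1i_1$ and $\pi_2i_2$ are the identity. Each of $\pi_1i_2$ and $\pi_2i_1$ is the
Frobenius endomorphism of degree $\Nm(w)$ composed with some $\rho_z$, $z\in F_w^\times$.
All of this is $G(\Af^w)$-equivariant.
\end{enumerate}
\end{theorem}

Where the references take $K'^w$ small enough, the neat case follows by passing to a
quotient by a free action. In the ramified case the action is free because the
uniformizing groups are torsion-free. In the split case, an automorphism of a smooth
proper curve of genus at least two with no fixed point on the generic fibre has none on
the special fibre.

\section{Sections of equivariant sheaves}\label{s:sections}

\subsection{}\label{ss:model}
In this section $K$ is neat away from $l$, and $\lf\ne\pf$ is a place above $l$. Let
$L/F_\lf$ be a finite extension, with integers $R$, uniformizer $\varpi$ and residue
field $k$. Let $K^\circ\supset K$ be the product of a maximal compact subgroup of
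$G(F_\lf)$ and the image of $K$ in $G(\Af^\lf)$. Theorem~\ref{thm:models} gives a tower
$\Xf^\circ$ over $R$ for the level $K^\circ$. Let $Z$ be its geometric special fibre.

A \emph{model} is a tower $\Xf$ of normal proper flat $R$-schemes with generic fibre
$X\otimes L$, such that the map to the generic fibre of $\Xf^\circ$ extends to
$\Xf\to\Xf^\circ$. We write $\overline{\Xf}=\Xf\otimes_R\kbar$.

The normalization of $\Xf^\circ$ in $X\otimes L$ is a model. Repeatedly blowing up the
reduced singular locus and normalizing leads to a regular scheme \cite{Li}. These
operations commute with \'etale base change, so regular models exist.

\subsection{}
We will use the fact that $SL_2(F_w)$ is perfect and has no proper subgroup of finite
index.

\begin{lemma}\label{lem:orbits}
Suppose that $D$ splits at $\lf$. Let $\Sigma$ be a finite set of closed points of $Z_U$
whose preimage in $Z$ is stable under $SL_2(F_\pf)$. Then every point of $\Sigma$ is
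supersingular.
\end{lemma}
\begin{proof}
Remove the supersingular points from $\Sigma$, and suppose that a component $C$ of $Z_U$
still meets $\Sigma$. Let $\Sigma_0$ be the set of supersingular points of $C$. Since
$\Pic^0(C)(\kbar)$ is torsion, there is a function $u$ on $C$ with divisor
$a(\Sigma\cap C)-b\Sigma_0$ for some $a,b>0$.

Choose a point $z=[m,g]$ of $Z$ above $\Sigma_0$, and let $\widetilde C$ be its connected
component. This is an integral scheme, stable under $SL_2(F_\pf)$. For
$h\in SL_2(F_\pf)$ the function $hu/u$ on $\widetilde C$ has no zeros or poles, so it is
constant. These constants form a character, which must be trivial. Every rational
function on $\widetilde C$ is algebraic over $\kbar(u)$, so it has a finite orbit and is
therefore fixed. Thus $SL_2(F_\pf)$ acts trivially on $\widetilde C$, and it fixes $z$.

Consider the group of $\gamma\in\Gbar(F)$ that fix $m$ and lie in $gK^\circ g^{-1}$ away
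from $\pf$ and $\lf$. As $z$ is fixed at every level, the closure of this group in
$PGL_2(F_\pf)$ contains the image of $SL_2(F_\pf)$. But its image in $PGL_2(F_\pf)$ is
discrete, because $\Dbar$ is totally definite. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:H0}
Let $\Fc$ be an equivariant coherent sheaf on $Z$, or on $\overline{\Xf}$ for any model
$\Xf$. Then $\HH^0(\Fc)$ has no nonzero invariant vector.
\end{theorem}
\begin{proof}
Taking the direct image, we may assume that $\Fc$ is a sheaf on $Z$. Let $s$ be an
invariant section and choose $v\notin S$ with $\eta_v\notin\mf$. It suffices to prove
that $hs=s$ for all $h\in SL_2(F_v)$, since then $\eta_vs=0$.

Let $z=[m,g]$ be a basic point of $Z$. Choose a compact open subgroup of
$\Gbar(F_\lf)$ fixing $m$. Let $\Gamma$ consist of the $\gamma\in\Gbar^1(F)$ that lie in
this subgroup at $\lf$, and in $gK^\circ g^{-1}$ away from $\lf$, $\pf$ and $v$. This is
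a $\{\pf,v\}$-arithmetic group, so it is finitely generated. It is dense in $SL_2(F_v)$
by strong approximation. For $\gamma\in\Gamma$, the component $h_\gamma\in H$ of
$g^{-1}\gamma g$ fixes $z$.

Let $I_z$ be the maximal ideal at $z$. For each $n$, the group $\Gamma$ acts linearly on
$\Fc_z/I_z^n\Fc_z$. This space is finite-dimensional over $\kbar$, because the
transition maps are \'etale. As $\kbar$ is a union of finite fields, a subgroup $\Gamma'$
of finite index acts trivially. It is still dense in $SL_2(F_v)$, so we can choose
$\gamma\in\Gamma'$ with $(h_\gamma)_v\in hSL_2(\Oc_{F,v})$. The other components of
$h_\gamma$ fix $s$. Hence $hs=h_\gamma s$, and this has the same image as $s$ in
$\Fc_z/I_z^n\Fc_z$.

Since $n$ is arbitrary, the support of $hs-s$ on a suitable $Z_U$ contains no basic
point. If $D$ ramifies at $\lf$, the support is empty. Otherwise it is finite, since
every component has a basic point. As $hs-s$ is invariant, Lemma~\ref{lem:orbits} shows
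that it is empty in this case too.
\end{proof}

\section{The generic fibre}\label{s:generic}

\begin{theorem}\label{thm:generic}
For any sufficiently small $K$ unramified at $\pf$, the space $\HH^1(X,\FF)$ has no
nonzero invariant vector. In particular \eqref{eq:etale} is injective.
\end{theorem}

By Lemmas~\ref{lem:v} and~\ref{lem:pullback} we may shrink $K$ at one new place and
assume that it is neat there. The invariant vectors of a given level form a
finite-dimensional Hecke module. So suppose that $f\in H^1(X_{K'},\FF)_\mf$ is an
invariant eigenvector, where $K'\subset K$ differs from $K$ only at $\pf$. We must show
that $f=0$.

\subsection{The auxiliary primes}
Let $M/F$ be a finite Galois extension that trivializes the Galois action on
$H^1(X_{K'},\FF_l)$ and contains the class field of $F^\times(K'\cap\Af^\times)$. Let
$\Qc$ be the set of primes outside $S$ that split completely in $M$.

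\begin{lemma}\label{lem:q}
For $\qf\in\Qc$ and $h\in GL_2(F_\qf)$, we have $\rho_h^*f=\rho_1^*f$ on
$X_{K'\cap hK'h^{-1}}$.
\end{lemma}
\begin{proof}
Add $\qf$ to $S$. Let $Y$ and $Y_0$ be the towers of geometric special fibres at $\qf$
for the levels $K$ and $K_0(\qf)$. By smooth and proper base change we may view $f$ as a
class on $Y$. Since $\HH^0(Y,\FF)=0$, Theorem~\ref{thm:models}(3) gives an exact sequence
\[0\to\HH^0(Y^{\mathrm{ss}},\FF)\to\HH^1(Y_0,\FF)
\xrightarrow{(i_1^*,i_2^*)}\HH^1(Y,\FF)^2.\]
Form $f'=\pi_1^*f-\pi_2^*f$ using the degeneracy maps at $\qf$. By the choice of $M$,
both Frobenius and $F_\qf^\times$ fix $f$. Hence $i_1^*f'=i_2^*f'=0$. So $f'$ is a smooth
function on $\Gbar(F)\backslash\Gbar(\Af)$ fixed by $SL_2(F_\pf)$. By strong
approximation it is fixed by $\Gbar^1(\Af)$. It is therefore killed by every $\eta_v$,
and $f'=0$.

In the limit over all levels, $f$ is thus fixed by $GL_2(\Oc_{F,\qf})$ and
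$\diag(\varpi_\qf,1)$. These generate $GL_2(F_\qf)$. The class $\rho_h^*f-\rho_1^*f$ dies
in the limit, and almost all Hecke operators act on it by the eigenvalues of $f$. It
vanishes by Lemmas~\ref{lem:v} and~\ref{lem:pullback}.
\end{proof}

\subsection{Periods}
For $g\in G(\Af)$ put $\Gamma_g=G(F)^+\cap gK'g^{-1}$. For $\gamma\in\Gamma_g$, a path
from $(g,x)$ to $(g,\gamma x)$ defines a loop in $X_{K'}(\mathbb C)$. Let $f(g,\gamma)$
be the value of $f$ on this loop. It is a homomorphism in $\gamma$, it vanishes on
scalars, and
\[f(\delta g\kappa,\delta\gamma\delta^{-1})=f(g,\gamma)
\qquad(\delta\in G(F)^+,\ \kappa\in K').\]
By Lemma~\ref{lem:q}, $f(gh,\gamma)=f(g,\gamma)$ whenever $\qf\in\Qc$,
$h\in GL_2(F_\qf)$, and both sides are defined.

\begin{lemma}\label{lem:period}
Let $\gamma\in\Gamma_g$ generate a quadratic extension $E/F$ not contained in $M$. For a
finite idele $t$ of $E$, the value $f(tg,\gamma)$ depends only on the Artin symbol of
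$\Nm_{E/F}(t)$ in $\Gal(M/F)^{\mathrm{ab}}$.
\end{lemma}
\begin{proof}
The function $t\mapsto f(tg,\gamma)$ is defined because $t$ commutes with $\gamma$. It is
unchanged under translation by totally positive elements of $E^\times$, by an open
subgroup, and by $E_\qf^\times$ for every $\qf\in\Qc$. So it factors through
$\Gal(E'/E)$ for a finite abelian extension $E'$ in which all primes above $\Qc$ split
completely.

Almost every prime of $E$ that has degree one over $F$ and splits completely in $EM$ lies
above $\Qc$. Hence $E'\subset EM$ by Chebotarev's theorem. Finally, restriction is an
isomorphism $\Gal(EM/E)\to\Gal(M/F)$. On abelianizations it takes the symbol of $t$ to
that of $\Nm_{E/F}(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Fix $\qf_0\in\Qc$. Choose $v\notin S\cup\{\qf_0\}$ as in Lemma~\ref{lem:v} and unramified
in $M$. Let $a_v$ and $s_v$ be the eigenvalues of $T_v$ and $S_v$ on $f$, so that
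$a_v^2\ne4s_v$. Fix $g$, and let $O$ be the set of $\gamma\in G^1(\Af)\cap gK'g^{-1}$ such
that:
\begin{itemize}
\item the characteristic polynomial of $\gamma_{\qf_0}$ is irreducible;
\item $(g^{-1}\gamma g)_v$ is conjugate under $GL_2(\Oc_{F,v})$ to a non-scalar diagonal
matrix congruent to $1$ modulo $v$.
\end{itemize}
This set is open and nonempty. We claim that $f(g,\gamma)=0$ for
$\gamma\in G^1(F)\cap O$.

The field $E=F(\gamma)$ is not contained in $M$, since $\qf_0$ does not split in it.
Changing $g$ by an element of $K'$, we may assume that $(g^{-1}\gamma g)_v$ is diagonal.
Put $P(t)=f(tg,\gamma)$ and $t_1=g_v\diag(\varpi_v,1)g_v^{-1}\in E_v^\times$. The
congruence at $v$ gives
\[a_vP(t)=\sum_\beta f(tg\beta,\gamma),\]
where $\beta$ runs over $\diag(\varpi_v,1)$, $\diag(1,\varpi_v)$ and the matrices
$\beta_a=\left(\begin{smallmatrix}\varpi_v&a\\0&1\end{smallmatrix}\right)$, with $a$
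representing the nonzero classes modulo $v$.

By Lemma~\ref{lem:period}, the first two terms both equal $P(tt_1)$. We have
$g\beta_aK'=u_ag\beta_1K'$, where $u_a=g_v\diag(a,1)g_v^{-1}\in E_v^\times$ has unit norm.
So Lemma~\ref{lem:period}, applied to $g\beta_1$, shows that the other $\Nm(v)-1$ terms
are equal to one another. Their sum is zero in $\FF$. Therefore
\[a_vP(t)=2P(tt_1),\qquad s_vP(t)=P(t\varpi_v)=P(tt_1^2).\]
It follows that $(a_v^2-4s_v)P=0$, which proves the claim.

By strong approximation there is a $\gamma_0\in G^1(F)\cap O$. Choose an open subgroup
$N\subset G^1(\Af)$ with $\gamma_0N\subset O$. By additivity, $f(g,-)$ vanishes on
$G^1(F)\cap N$. By Chevalley's theorem, every subgroup of finite index in $\Oc_F^\times$
is a congruence subgroup. So if $K''$ is small enough, each element of
$G(F)^+\cap gK''g^{-1}$ has as its norm the square of a unit close to $1$, and is the
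product of a scalar in $K'$ and an element of $G^1(F)\cap N$.

Take $K''$ normal in $K'$, and small enough for finitely many $g$ representing all the
components of $X_{K'}$. Then $f$ vanishes on $X_{K''}$, and $f=0$ by
Lemmas~\ref{lem:v} and~\ref{lem:pullback}. The assertion about \eqref{eq:etale} follows
from Lemma~\ref{lem:formal}.
\end{proof}

\section{The special fibre}\label{s:special}

We return to the setting of section~\ref{ss:model}. Call an equivariant coherent sheaf
$\Fc$ on $\overline{\Xf}$ \emph{good} if $\HH^0(\Fc)=0$ and $\HH^1(\Fc)$ has no nonzero
invariant vector. This property is unaffected by direct image under a finite morphism, or
under the absolute Frobenius $\sigma$.

\begin{lemma}\label{lem:good}
Extensions and equivariant subsheaves of good sheaves are good.
\end{lemma}
\begin{proof}
For extensions, use the long exact sequence. If $\Fc\subset\Fc'$ with $\Fc'$ good, then
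$\HH^0(\Fc)=0$ and
\[0\to\HH^0(\Fc'/\Fc)\to\HH^1(\Fc)\to\HH^1(\Fc')\]
is exact. Apply Theorem~\ref{thm:H0} to $\Fc'/\Fc$.
\end{proof}

\subsection{The structure sheaf}

\begin{theorem}\label{thm:H1}
For every model $\Xf$, the structure sheaf of $\overline{\Xf}$ is good.
\end{theorem}
\begin{proof}
Suppose first that $Y=\overline{\Xf}$ is reduced. Then specialization is bijective on
geometric connected components and surjective on their fundamental groups
\cite[Exp.~X]{SGA1}. Hence $\HH^0(\Oc_Y)=0$, and $\HH^1(Y,\FF_l)$ embeds in
$\HH^1(X,\FF_l)$. The map $\Oc_Y\to\sigma_*\Oc_Y$ is injective, so we have an exact
sequence
\[0\to\HH^0(\sigma_*\Oc_Y/\Oc_Y)\to\HH^1(\Oc_Y)\xrightarrow{\sigma}\HH^1(\Oc_Y).\]
By Theorem~\ref{thm:H0}, $\sigma$ is injective on invariant vectors.

Let $W$ be the space of invariant vectors in $H^1(Y_U,\Oc)_\mf\subset\HH^1(\Oc_Y)$. It is
finite-dimensional over $\kbar$, and $\sigma$ is an injective semilinear endomorphism of
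it. So $W$ is spanned by vectors fixed by $\sigma$. By the Artin--Schreier sequence, these
are invariant vectors of $\HH^1(Y,\FF_l)$. They vanish by Theorem~\ref{thm:generic}. Thus
$\Oc_Y$ is good.

In general, the reduced fibre theorem \cite{BLR95} gives a finite extension $R'$ of $R$
such that the normalization $\Xf'$ of $\Xf\otimes_RR'$ has reduced special fibre. One
extension serves for the whole tower, because the transition maps are \'etale. So $\Xf'$
is a model over $R'$, finite over $\Xf$. The structure sheaf of $\Xf'\otimes_R\kbar$ is an
iterated extension of structure sheaves of geometric special fibres of $\Xf'$, and so it is
good. Since $\Xf$ is normal, $\Oc_\Xf/\varpi$ injects into the direct image of
$\Oc_{\Xf'}/\varpi$. Now apply Lemma~\ref{lem:good}.
\end{proof}

\subsection{Higher weight}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Here $K=K^\circ$. The case $i=0$ follows from Theorem~\ref{thm:H0} and
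Lemma~\ref{lem:formal}. For $j\geq1$, Serre duality gives $H^1(Z_K,\Omega^j)_\mf=0$. It
remains to show that $\Omega^{-j}$ is good for $j\geq0$, and Theorem~\ref{thm:H1} covers
$j=0$. We will embed the other powers using a weight two form on a cover of $Z$.

Let $\mathfrak W$ be the fibre product of two copies of the semistable tower of level
$K_0(\lf)$ over $\Xf^\circ$, both mapped by $\pi_2$. It is flat over $R$. Its generic
fibre is the disjoint union of the diagonal and a tower $X'$ of Shimura curves with
$\Gamma_0(\lf^2)$-level structure. Composing the two projections with $\pi_1$ gives finite
maps $a,b:\mathfrak W\to\Xf^\circ$, which differ on every component of $X'$.

Since $\pi_2i_1$ is inseparable, the special fibre of $\mathfrak W$ is generically
non-reduced along the diagonal copy of $i_1(Z)$. The closure of the generic diagonal has
reduced special fibre. So the closure of $X'$ contains this copy of $i_1(Z)$, and on it
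$a=b$. Let $\Xf'$ be the normalization of the closure of $X'$, with $L$ large enough that
its geometric special fibre $Y$ is reduced. Via $a$, this is a model of $X'$. The union
$Y_1$ of the components of $Y$ on which $a=b$ maps onto $Z$.

At the generic point of such a component of the special fibre, let $n\geq1$ be maximal
with $a^*\equiv b^*\pmod{\varpi^n}$. Then $\varpi^{-n}(b^*-a^*)$ reduces to a nonzero
derivation, that is, to a nonzero rational section of $a^*\Omega^{-1}$. Take its inverse,
and take zero on the components outside $Y_1$. We obtain a rational section $s$ of
$a^*\Omega$ on $Y$, which is fixed by $H$.

By weak approximation in $\Gbar$, any two supersingular points of $Z_U$ have lifts in the
same $H$-orbit. In particular $Y_1\to Z$ has constant degree $d$. The norm of $s|_{Y_1}$
is a rational section $\theta$ of $\Omega^d$ fixed by $H$. By Lemma~\ref{lem:orbits}, $s$
is regular away from the supersingular points, and $\theta$ has no zeros or poles there.
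The order of $\theta$ is the same at all supersingular points, and it is positive because
$\deg\Omega>0$.

Thus $s^r\theta^u$ is regular on $Y$ for $1\leq r\leq d$ and $u$ large. For all large $j$
we get an equivariant injection $\Omega^{-j}\to a_*\Oc_Y$, and $\Omega^{-j}$ is good by
Theorem~\ref{thm:H1} and Lemma~\ref{lem:good}. For arbitrary $j\geq1$, use the injection
$\Omega^{-j}\to\sigma^e_*\Omega^{-jl^e}$ with $e$ large.
\end{proof}

\section{N\'eron model lemmas}\label{s:neron}

In this section $L$ is a finite extension of $F_\lf$ for some $\lf\mid l$, with integers
$R$, uniformizer $\varpi$ and residue field $k$.

\begin{lemma}\label{lem:Lie}
Suppose that $K$ is neat away from $l$ and that $\lf\ne\pf$. Let $\Xf$ be a regular
model, and let $K'$ be $K$ or $K_0(\pf)$. Then the identification
$\Lie J_{K'}=H^1(X_{K'},\Oc)$ induces an isomorphism
\[H^1(\Xf_{K'},\Oc)_\mf\cong(\Lie\Jc_{K'})_\mf.\]
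\end{lemma}
\begin{proof}
We drop the subscript $K'$ and work over $L$. Raynaud's description of the N\'eron model
gives a map $H^1(\Xf,\Oc)\to\Lie\Jc$ extending the generic identification
\cite[Theorem~3.1]{LLR}. (Apply this to each connected component over its field of
constants, and take Weil restrictions.) The $\varpi$-torsion of $H^1(\Xf,\Oc)_\mf$ is a
quotient of $H^0(\Xf,\Oc/\varpi)_\mf$, which vanishes by Theorem~\ref{thm:H1}. So the map
is injective at $\mf$.

For the projection $q:X\times J\to J$, the Leray spectral sequence gives a
Hecke-equivariant exact sequence
\[\Pic(X\times J)\to\Pic_{X/L}(J)\to H^2(J,q_*\GG_m).\]
The sheaf $q_*\GG_m$ consists of $\GG_m$-valued functions on the geometric components of
$X$, so $\eta_v$ kills it. Hence the morphism $\eta_v:J\to\Pic_{X/L}$ comes from a line
bundle on $X\times J$. This extends to a line bundle $\mathcal L$ on the regular scheme
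$\Xf\times_R\Jc$.

Let $\xi\in\Lie\Jc\subset\Jc(R[\epsilon])$, where $\epsilon^2=0$. Then
$\xi^*\mathcal L\otimes0^*\mathcal L^{-1}$ defines an element of
\[\ker\big(\Pic(\Xf\otimes R[\epsilon])\to\Pic(\Xf)\big)=H^1(\Xf,\Oc)\]
whose image is $\eta_v\xi$. Choosing $\eta_v\notin\mf$ gives surjectivity.
\end{proof}

For an isogeny $\phi:A\to A'$ over $L$, put $c(\phi)=[\Lie\Ac':\phi\Lie\Ac]$. The next
lemma is essentially the local calculation in the isogeny invariance of the Birch and
Swinnerton-Dyer conjecture \cite[I.7]{Mi}. It is closely related to Chai's theorem that
dual abelian varieties have the same base change conductor \cite{Ch}.

\begin{lemma}\label{lem:isogeny}
We have $c(\phi)c(\phi^\vee)=\#(R/(\deg\phi)R)$.
\end{lemma}
\begin{proof}
Let $z(\phi)$ be the order of the cokernel of $A(L)\to A'(L)$ divided by the order of its
kernel. The Haar measure determined by $\Lie\Ac$ gives $A(L)$ the volume
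$\#\Ac(k)/(\#k)^{\dim A}$. Comparing volumes gives
\[z(\phi)=c(\phi)\,\#\Ac'(k)/\#\Ac(k).\]
Now $\#\Ac(k)=\#\Ac^\vee(k)$, and likewise for $A'$. Indeed $\#\Ac^0(k)$ is an isogeny
invariant, and the component groups of $\Ac$ and $\Ac^\vee$ are dual under Grothendieck's
pairing \cite{Be,Mc}. Hence $c(\phi)c(\phi^\vee)=z(\phi)z(\phi^\vee)$.

Put $N=\ker\phi$. By Tate duality, the cokernels of $\phi$ and $\phi^\vee$ on $L$-points
are exact annihilators of each other in $H^1(L,N)$ and $H^1(L,N^\vee)$. Therefore
\[z(\phi)z(\phi^\vee)=\frac{\#H^1(L,N)}{\#H^0(L,N)\,\#H^2(L,N)}=\#(R/(\deg\phi)R),\]
by the local Euler characteristic formula \cite[I.2, I.3]{Mi}.
\end{proof}

Let $V$ be a profinite Hecke module whose pro-$l$ part is finitely generated over
$\ZZ_l$. We write $V^\natural$ for the sum of the localizations of this part at all
non-Eisenstein ideals. It is a direct summand of $V$.

\begin{proposition}\label{prop:criterion}
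Suppose that, on the modules $(\Lie\Jc)^\natural$, the map $\pi^*$ has torsion-free
cokernel and the map $\pi_*$ is surjective. Then both sequences of
Theorem~\ref{thm:main}(2) are exact at every non-Eisenstein ideal, and $\pi^*$ is
injective on $(\Jc_K(k)^2)^\natural$.
\end{proposition}
\begin{proof}
Write $A\xrightarrow{i}B\xrightarrow{j}C$ for $J_K^2\to J_{K_0(\pf)}\to J^{\new}$. The
kernel of $i$ is finite, since local components of cuspidal representations of $GL_2$ are
infinite-dimensional. Let $\TT$ act on dual abelian varieties through the involution $*$.
The principal polarizations identify $i^\vee$ with $\pi_*$ and $C^\vee$ with $J_{\new}$.
The isogenies $\phi=i^\vee i$ and $\psi=jj^\vee$ are self-dual and Hecke-equivariant.
Write $c^\natural$ for the non-Eisenstein part of the index $c$.

We claim that $c^\natural(\phi)=c^\natural(\psi)$. A Hecke operator that kills the kernel
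of an equivariant isogeny factors through that isogeny, and so kills its cokernel on Lie
algebras. Factor $\phi=\phi_2\phi_1$ with $\ker\phi_1=(\ker\phi)^\natural$. The preceding
remark gives $c^\natural(\phi)=c(\phi_1)$. We also have $\phi=\phi_1^\vee\phi_2^\vee$, and
$*$ permutes the non-Eisenstein ideals, so $c^\natural(\phi)=c(\phi_1^\vee)$. By
Lemma~\ref{lem:isogeny},
\[c^\natural(\phi)^2=\#(R/nR),\qquad n=\#(\ker\phi)^\natural.\]
The same formula holds for $\psi$. By Theorem~\ref{thm:generic}, $(\ker i)^\natural=0$.
Dually, $(\ker i^\vee/C^\vee)^\natural=0$. So $i$ maps $(\ker\phi)^\natural$
isomorphically onto $(iA\cap C^\vee)^\natural=(\ker\psi)^\natural$. This proves the claim.

Let $\mathfrak a,\mathfrak b,\mathfrak c,\mathfrak c'$ be the non-Eisenstein parts of the
Lie algebras of the N\'eron models of $A,B,C,C^\vee$. Let $\mathfrak n$ be the kernel of
$i^\vee$ on $\mathfrak b$. By hypothesis $i^\vee\mathfrak b=\mathfrak a$, and the kernel
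of $j$ on $\mathfrak b$ is $i\mathfrak a$. Hence
\begin{align*}
c^\natural(\phi)&=[\mathfrak b:i\mathfrak a\oplus\mathfrak n],\\
c^\natural(\psi)&=[\mathfrak c:j\mathfrak b]\,
[\mathfrak b:i\mathfrak a\oplus\mathfrak n]\,[\mathfrak n:j^\vee\mathfrak c'].
\end{align*}
The claim forces $j\mathfrak b=\mathfrak c$ and $j^\vee\mathfrak c'=\mathfrak n$. So both
sequences are exact.

Let $A_1$ be the kernel of the reduction map $A(L)\to\Ac(k)$, and define $B_1$ and $C_1$
in the same way. The group $A_1$ has a complete functorial filtration with graded pieces
$\Lie\Ac\otimes\varpi^nR/\varpi^{n+1}R$ for $n\geq1$. It follows that
\[0\to A_1^\natural\to B_1^\natural\to C_1^\natural\to0\]
is exact. Suppose that $x\in A(L)^\natural$ and $ix\in B_1$. Since $jix=0$, we have $ix=iy$
for some $y\in A_1^\natural$. As $(\ker i)^\natural=0$, we get $x=y$. The reduction map is
surjective, so $i$ is injective on $\Ac(k)^\natural$.
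\end{proof}

\section{Ihara's lemma}\label{s:ihara}

\subsection{Lie algebras}

\begin{proposition}\label{prop:hyp}
If $K$ is neat away from $l$, the hypotheses of Proposition~\ref{prop:criterion} hold for
every $\lf\mid l$ and every finite extension $L/F_\lf$.
\end{proposition}
\begin{proof}
If $\lf\ne\pf$, take a regular model. If $\lf=\pf$, take the base change to $R$ of the
models in Theorem~\ref{thm:models}. In either case, at both levels,
\[(\Lie\Jc)_\mf=H^1(\Xf,\Oc)_\mf.\]
This is Lemma~\ref{lem:Lie} in the first case. In the second it holds because
$\Jc^0=\Pic^0_{\Xf/R}$ for a semistable curve \cite[\S9.7]{BLR}.

Let $\omega$ be the dualizing sheaf. By Grothendieck duality, the $R$-dual of this module
is $H^0(\Xf,\omega)_{\mf^*}$, and the dual of $\pi_*$ is $\pi^*$. Moreover
$H^1(\Xf,\Oc)\otimes\kbar=H^1(\overline{\Xf},\Oc)$, and $H^0(\Xf,\omega)\otimes\kbar$
embeds in $H^0(\overline{\Xf},\omega)$. So it suffices to show that $\pi^*$ is injective on
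\[H^0(\overline{\Xf}_K,\omega)_\mf^2\qquad\text{and}\qquad
H^1(\overline{\Xf}_K,\Oc)_\mf^2\]
for every non-Eisenstein $\mf$. For $\lf\ne\pf$ this follows from Theorems~\ref{thm:H0}
and~\ref{thm:H1} and Lemma~\ref{lem:formal}.

Let $\lf=\pf$. By Theorem~\ref{thm:models}(3), the composite $(i_1^*,i_2^*)\circ\pi^*$ is
the identity plus an antidiagonal matrix with entries of the form $\Frob^*\rho_z^*$. On
differentials $\Frob^*=0$, which settles $H^0$.

On $H^1(\Oc)$, the map $\Frob^*$ is nilpotent on the largest subspace on which $\sigma$ is
nilpotent. So the composite is injective on the square of that subspace. It follows that
$\sigma$ is injective on $\ker\pi^*$. As in Theorem~\ref{thm:H1}, this kernel is therefore
spanned by pairs of classes in
$H^1(\overline{\Xf}_K,\FF_l)_\mf=H^1(X_K,\FF_l)_\mf$ that die in
$H^1(\overline{\Xf}_{K_0(\pf)},\FF_l)$. Such pairs lie in the kernel of \eqref{eq:etale},
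and vanish by Theorem~\ref{thm:generic}.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (a). The complexes in (2) have finite homology, whose $\mf$-part is supported
above $l$. N\'eron models commute with completion, so (2) follows from
Propositions~\ref{prop:criterion} and~\ref{prop:hyp}.

Let $\mathcal N$ be the kernel of $\pi^*:\Jc_K^2\to\Jc_{K_0(\pf)}$. Multiplication by some
positive integer on $J_K^2$ factors through $\pi^*$, so that integer kills $\mathcal N$.
Thus $\TT$ acts on $\mathcal N$ through a finite ring. The localization $\mathcal N_\mf$ is
then a direct factor of the group scheme $\mathcal N$, killed by some power $l^n$. Part (1)
says that it is trivial. Its generic fibre is trivial by Theorem~\ref{thm:generic}.

Over $R[1/l]$, the group $\mathcal N_\mf$ is a direct factor of the kernel of a map between
the \'etale group schemes $\Jc_K^2[l^n]$ and $\Jc_{K_0(\pf)}[l^n]$. So it is \'etale and
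separated, and hence trivial.

At a place above $l$, part (2) shows that the conormal module of the unit section of
$\mathcal N_\mf$ vanishes. The unit section is therefore an open immersion. N\'eron models
commute with unramified base change, so Proposition~\ref{prop:criterion} shows that
$\mathcal N_\mf$ has no nonzero point over any finite extension of the residue field. The
unit section is thus surjective, and (1) follows.

Now assume (b). Choose $w_0\notin S$, unramified over a rational prime at least $5$, such
that $\Nm(w_0)\not\equiv1\pmod l$ and either $\Nm(w_0)\not\equiv-1\pmod l$ or
$T_{w_0}\notin\mf$. Such a place exists by Chebotarev's theorem. Otherwise $F(\zeta_l)/F$
would be quadratic and the trace of $\rhobar_\mf$ would vanish outside
$\Gal(\overline F/F(\zeta_l))$, so that $\rhobar_\mf$ would be induced from $F(\zeta_l)$.

Let $K'\subset K$ consist of the elements that are upper triangular unipotent modulo
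$w_0$. It is neat at $w_0$, and its index in $K_0(w_0)$ is prime to $l$. Compose the
pullback $J_K\to J_{K'}$ with the trace to $J_{K_0(w_0)}$, and then with $\pi_{1*}$ or
$\pi_{2*}$ at $w_0$. Up to units at $\mf$ we obtain $1+\Nm(w_0)$ and $T_{w_0}$. So one of
the two composites is an element $t\in\TT\setminus\mf$.

These maps commute with the degeneracy maps at $\pf$ and with the Hecke operators away
from $w_0$. Hence, on the kernel in (1) and on the homology in (2), $t$ factors through
the corresponding module for $K'$. Case (a) for $K'$ completes the proof.
\end{proof}

\subsection{A counterexample}\label{ss:example}
The dihedral exception in (b) cannot be removed.

\begin{proposition}
Let $F=\QQ(\sqrt6)$ and $l=3$. Let $D$ be ramified at one real place and at the place
$\lf$ above $3$. There are a sufficiently small $K$, a place $\pf$, a non-Eisenstein $\mf$
and a finite extension $L/F_\lf$ such that
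\[\pi_1^*:\Jc_K(\kbar)_\mf\to\Jc_{K_0(\pf)}(\kbar)_\mf\]
is not injective.
\end{proposition}
\begin{proof}
Put $\zeta=\zeta_3$ and $E=F(\zeta)=F(\sqrt{-2})$. The place $\lf$ splits in $E$, so $E$
does not embed in $D$. It does embed in $\Dbar$, which is split at every finite place. Fix
a maximal order $\Oc_{\Dbar}\supset\Oc_E$. Choose a quadratic idele class character $\chi$
of $E$ that is trivial on $E_\lf^\times$ and differs from its conjugate. For example, take
the character of $E(\sqrt\alpha)$, where $\alpha$ is a square above $\lf$ and
$\alpha/\overline\alpha$ is not a square.

Let $S'$ be a nonempty finite set of places, not containing $\lf$, outside which $\chi$ is
unramified. For $w\in S'$ put $K_w=\langle\zeta\rangle(1+\varpi_w^n\Oc_{\Dbar,w})$, with
$n$ large. At the other places take the units of $\Oc_{\Dbar,w}$, or of the maximal order
of $D_\lf$. Then $\chi$ is trivial on the ideles of $E$ that lie in $K^\lf$.

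If the eigenvalue ratio of an element of $K_w$, $w\in S'$, is a root of unity, then its
cube is $1$. So a non-scalar element of $G(F)$ or $\Gbar(F)$ that lies in a conjugate of
$K^\lf$, and has finite order modulo scalars, has order $3$ modulo scalars and generates a
copy of $E$. In particular $K$ is sufficiently small.

Let $\mathcal T$ be the tree of $PGL_2(F_\lf)$. By uniformization, over a large enough $L$
the curve $X_K$ has a semistable model with rational components and dual graph
\[\Gc_K=\Gbar(F)\backslash\big(\mathcal T\times\ZZ\times G(\Af^\lf)/K^\lf\big);\]
see \cite{Ku} for the effect of torsion. Modulo scalars, the stabilizers of vertices and
edges have order $1$ or $3$. We take $L$ large enough that the same description holds at
level $K_0(\pf)$, for the place $\pf$ chosen below, and that $J_K[3]$ is rational.

The toric part of $J_K[3]$ is exactly the part that reduces to zero in $\Jc_K(\kbar)$. So
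the quotient $H_1(\Gc_K,\FF_3)$ of $J_K[3]$ embeds functorially in $\Jc_K(\kbar)$. On these
groups the trace is the direct image of cycles. The pullback sends an edge $e$ to the sum
of the edges $e'$ above it, each counted with its ramification index, which is the index of
the stabilizer of $e'$ in that of $e$ (see \cite[Exp.~IX]{SGA7} and \cite{Ri90}).

Let $\mathcal T_E\subset\mathcal T$ be the apartment of $E_\lf^\times$, with a chosen
orientation. Let $I$ be the image in $G(\Af^\lf)/K^\lf$ of the ideles of $E$ away from
$\lf$. The element $\zeta$ fixes $\mathcal T_E\times\ZZ\times I$ pointwise. We claim that
\[\Gc_E=E^\times\backslash(\mathcal T_E\times\ZZ\times I)\]
injects into $\Gc_K$. An element $\gamma\in\Gbar(F)$ that identifies two of its points
preserves their common stabilizer modulo scalars, so it normalizes $E$. If
$\gamma\notin E^\times$, then $K_w$ contains an element of trace zero for $w\in S'$. Its
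eigenvalue ratio is $-1$, which is impossible.

Thus $\Gc_E$ is a finite union of oriented circles in $\Gc_K$. Weight each of its edges by
the value of $\chi$ on its coordinate in $I$. This gives a nonzero cycle
$\lambda\in H_1(\Gc_K,\FF_3)$.

Let $v\notin S'\cup\{\lf\}$. The edges of $\Gc_{K_0(v)}$ above an edge of $\Gc_E$
correspond to the orbits of $\zeta$ on the projective line over the residue field at $v$.
The ramification index is the size of the orbit, so modulo $3$ only fixed points
contribute. There are none if $v$ is inert in $E$, and two if
$v=\mathfrak v\overline{\mathfrak v}$ splits. It follows that $T_v\lambda=0$ in the first
case and $T_v\lambda=(\chi(\mathfrak v)+\chi(\overline{\mathfrak v}))\lambda$ in the second.
Also $S_v\lambda=\chi(\varpi_v)\lambda$.

So $\lambda$ is killed by a maximal ideal $\mf$ with $\rhobar_\mf$ induced from $\chi$.
This representation is absolutely irreducible, because $\chi$ differs from its conjugate.
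Finally take $\pf\notin S'$ inert in $E$. The same count gives $\pi_1^*\lambda=0$.
\end{proof}

\end{document}
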